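\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inj}{inj}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Heat invariants, Ricci flow and the audibility of constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show in every dimension that a metric which is uniformly close to a
closed space form, and which has the same first three heat invariants,
has constant curvature. No assumption on its curvature is made. The same
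holds for manifolds which are Gromov--Hausdorff close to the space form
and have Ricci curvature bounded below. In particular the round sphere
is determined by its spectrum among all manifolds with
$\Ric\ge n-1-\delta(n)$. The proof uses a combination of Lovelock
integrals whose derivative along the Ricci flow is cubic in the
deviation from constant curvature. The method also gives
$C^\infty$--compactness of isospectral families which are almost
Euclidean at a fixed scale. Whether the round sphere of dimension
$n\ge7$ is determined by its spectrum among all manifolds remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(N,g)$ be a closed connected Riemannian manifold of dimension
$n\ge3$ with scalar curvature $s$. The eigenvalues $\lambda_j$ of its
Laplacian determine $n$ and the heat invariants $a_k(g)$, which are
defined by
\[
 \sum_j e^{-t\lambda_j}\sim(4\pi t)^{-n/2}\sum_{k\ge0}a_k(g)\,t^k,
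 \qquad t\to0+.
\]
It is an old question whether the spectrum detects constant sectional
curvature, and in particular whether it characterizes the round sphere
(cf.\ \cite{BGM}). {\sc Tanno} \cite{Ta1} proved that it characterizes
$S^n$ for $n\le6$. The obstacle in higher dimensions is a sign: the
integrand of $360\,a_2$ contains the squared norm of the trace--free
Ricci tensor with the coefficient $2(6-n)/(n-2)$.

For arbitrary $n$ there are local theorems. They are due to
{\sc Tanno} \cite{Ta2} for the sphere, to {\sc Kuwabara} \cite{Ku} for
flat manifolds and to {\sc Sharafutdinov} \cite{Sh} for hyperbolic
manifolds. In each of them the hypotheses force the curvature of the
competing metric to be almost constant from the outset.

The purpose of this paper is to dispense with that assumption. Fix a
closed connected $n$--manifold $(M,g_0)$ of constant curvature
$\kappa\in\{-1,0,1\}$. For any metric $g$ put
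\[
 (Z_g)_{ijkl}:=R_{ijkl}-\kappa\,(g_{ik}g_{jl}-g_{il}g_{jk}),\qquad
 E(g):=\int|Z_g|^2\,d\mathrm{vol}_g .
\]
Thus $E(g)=0$ if and only if $g$ has constant curvature $\kappa$.

\begin{theorem}\label{A}
There are constants $b_0,b_1$, depending only on $n$, with the following
property. For $K\ge0$ there is $\delta=\delta(M,g_0,K)>0$ such that
\begin{equation}\label{main}
 E(g)\le 360\big(a_2(g)-a_2(g_0)\big)
 +b_1\kappa\big(a_1(g)-a_1(g_0)\big)
 +b_0\kappa^2\big(a_0(g)-a_0(g_0)\big)
\end{equation}
for every closed connected $n$--manifold $(N,g)$ which satisfies one of
the conditions
\begin{enumerate}
\item[\rm(i)] $N=M$ and $(1-\delta)g_0\le g\le(1+\delta)g_0$,
\item[\rm(ii)] $\Ric_g\ge-K$ and $d_{GH}((N,g),(M,g_0))\le\delta$.
\end{enumerate}
In particular, if such a manifold is isospectral to $(M,g_0)$, then it
has constant curvature $\kappa$.
\end{theorem}

Neither condition bounds the sectional curvature. For the sphere,
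closeness need not be assumed separately:

\begin{corollary}\label{S}
For every $n\ge3$ there is $\delta(n)>0$ such that a closed connected
$n$--manifold with $\Ric\ge n-1-\delta(n)$ and with the same
$a_0,a_1,a_2$ as the unit sphere is isometric to the unit sphere.
\end{corollary}

Our second theorem concerns arbitrary spectra. Isospectral sets of
surfaces are compact by {\sc Osgood}, {\sc Phillips} and {\sc Sarnak}
\cite{OPS}. Compactness theorems in dimension three, under additional
hypotheses, were obtained by {\sc Anderson} \cite{An} and by
{\sc Brooks}, {\sc Perry} and {\sc Petersen} \cite{BPP}. In arbitrary
dimension compactness is known if the sectional curvature is bounded on
both sides ({\sc Zhou} \cite{Zh}). We replace this bound by a condition
on small balls. Let $\omega_n$ be the volume of the Euclidean unit ball.

\begin{theorem}\label{B}
Let $\mathcal F$ be a family of closed connected Riemannian
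$n$--manifolds on which each $a_k$ is bounded, for instance an
isospectral family. Then $\mathcal F$ is precompact in the
$C^\infty$--topology, modulo diffeomorphisms, in each of the following
cases.
\begin{enumerate}
\item[\rm(i)] $\mathcal F$ consists of metrics $g$ with
$(1-\delta)\bar g\le g\le(1+\delta)\bar g$ on one closed Riemannian
manifold $(X,\bar g)$, where $\delta=\delta(X,\bar g)>0$.
\item[\rm(ii)] There is $\rho>0$ such that all members of $\mathcal F$
satisfy
\begin{equation}\label{ae}
 \Ric\ge-\delta\rho^{-2},\qquad
 \Vol B(x,\rho)\ge(1-\delta)\omega_n\rho^n\quad\text{for all }x,
\end{equation}
where $\delta=\delta(n)>0$.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{A} runs as follows. Modulo $a_0$ and $a_1$,
the invariant $a_2$ is the sum of a positive definite integral and a
multiple of a functional $\cL$ whose first variation is algebraic and
quadratic in $Z$. We do not estimate $\cL$ directly. Instead we
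differentiate it along the Ricci flow, which gives a term of size
$\int|Z|^3$. The flow satisfies $|Z|\le\eps/t$. Although this bound is
not integrable, an integration by parts in $t$ yields
\[
 \int_0^T\!\!\int|Z|^3\le C\eps\,E(g).
\]
The Ricci flow was used to transfer curvature inequalities across
$C^0$--perturbations by {\sc Bamler} \cite{Ba} and
{\sc Burkhardt-Guim} \cite{BG}, in both cases for lower bounds on the
scalar curvature.

We stress that we do not settle the unrestricted problem for $n\ge7$.
Our results do not exclude an isospectral manifold which is far from
the space form.

\section{Review of heat invariants and Ricci flow}

Unless indicated otherwise, $C$ denotes a constant depending only on
$n$ and on the order $k$ under consideration. Integrals are taken with
respect to the Riemannian measure. We write $A*B$ for a linear
combination of contractions of $A\otimes B$, and
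$\Delta=-\nabla^*\nabla$.

The first heat invariants are (see \cite{BGM})
\begin{equation}\label{a012}
 a_0=\Vol,\qquad a_1=\frac16\int s,\qquad
 a_2=\frac1{360}\int\big(5s^2-2|\Ric|^2+2|\Rm|^2\big).
\end{equation}
By a \emph{higher term of weight $2k$} we mean a universal linear
combination of integrals of complete contractions of
\[
 \nabla^{j_1}\Rm\otimes\dots\otimes\nabla^{j_l}\Rm,\qquad
 l\ge3,\quad \sum_i(j_i+2)=2k .
\]
For $k\ge3$ there is $c_k>0$ such that, up to a higher term of weight
$2k$,
\begin{equation}\label{lead}
 a_k=(-1)^kc_k\int\Big((k^2-k-1)|\nabla^{k-2}s|^2
 +2|\nabla^{k-2}\Ric|^2\Big),
\end{equation}
see {\sc Branson}, {\sc Gilkey} and {\sc \O rsted} \cite{BGO}.

We call $g$ \emph{$(\eps,T)$--regular} if the Ricci flow
$\partial_tg(t)=-2\Ric$, $g(0)=g$, exists on $[0,T]$ and satisfies
$t|\Rm|\le\eps$ there. Two known theorems provide such metrics. The
first is the stability of the Ricci--DeTurck flow under uniformly small
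perturbations ({\sc Simon} \cite{Si}, {\sc Koch} and {\sc Lamm}
\cite{KL}; see \cite[Sec.~3]{BG} for the form used here).

\begin{theorem}\label{F1}
Let $(X,\bar g)$ be closed, with Ricci flow $\bar g(t)$. There are
positive constants $T_0,\delta_0,C_j$, depending on $(X,\bar g)$, such
that the following holds. If $g$ is a smooth metric with
$\|g-\bar g\|_\infty\le\delta_0$, then its Ricci flow exists on
$[0,T_0]$, and there are diffeomorphisms $\varphi_t$ with
\[
 \big|\nabla_{\bar g(t)}^j\big(\varphi_t^*g(t)-\bar g(t)\big)\big|
 \le C_j\,t^{-j/2}\,\|g-\bar g\|_\infty,\qquad j\ge0,\quad 0<t\le T_0 .
\]
\end{theorem}

It follows that $t|\Rm|\le C(X,\bar g)\,(\|g-\bar g\|_\infty+t)$. So,
given $\eps>0$, the metric $g$ is $(\eps,T)$--regular as soon as $T$ and
$\|g-\bar g\|_\infty$ are small enough.

The second is {\sc Perelman}'s pseudolocality theorem
\cite[Sec.~10]{Pe}. Its isoperimetric hypothesis follows from
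\eqref{ae} by {\sc Cavalletti} and {\sc Mondino} \cite{CM}. The bound
on the injectivity radius follows from \cite[Cor.~10.2]{Pe} and
\cite{CGT}, and the distance estimate is in \cite[Sec.~1]{HKRX}.

\begin{theorem}\label{F2}
There is $c(n)\in(0,1)$, and for $\eps>0$ there are $\delta,\tau>0$
depending only on $n$ and $\eps$, such that a closed manifold satisfying
\eqref{ae} is $(\eps,\tau\rho^2)$--regular. Moreover, for
$0<t\le\tau\rho^2$ one has $\inj g(t)\ge c(n)\sqrt t$ and
\[
 |d_{g(t)}(x,y)-d_g(x,y)|\le\eps\sqrt t\qquad
 \text{if }\ d_{g(t)}(x,y)\le c(n)\sqrt t .
\]
\end{theorem}

We also use two theorems of {\sc Colding} \cite{Co1,Co2}. If closed
$n$--manifolds with $\Ric\ge-K$ converge in the Gromov--Hausdorff sense
to a closed $n$--manifold, then the total volumes and the volumes of
balls converge. If closed $n$--manifolds with $\Ric\ge n-1$ have volumes
tending to $\Vol S^n$, then they converge to $S^n$ in the
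Gromov--Hausdorff sense.

\section{A functional with quadratic first variation}

For an algebraic curvature tensor $A$ with Ricci contraction $A_{ij}$
and scalar contraction $\sigma$ put
\begin{align*}
 Q(A)&:=A_{ijkl}A^{ijkl}-4A_{ij}A^{ij}+\sigma^2,\\
 G(A)_{ij}&:=A_{ij}-\tfrac12\sigma g_{ij},\\
 H(A)_{ij}&:=2\sigma A_{ij}-4A_{ik}A_j{}^k-4A^{kl}A_{ikjl}
 +2A_{iklm}A_j{}^{klm}-\tfrac12Q(A)g_{ij}.
\end{align*}
The derivatives of $\int s$ and $\int Q(\Rm)$ in the direction of a
symmetric tensor $h$ are $-\int\langle G(\Rm),h\rangle$ and
$-\int\langle H(\Rm),h\rangle$, respectively. The second formula is due
to {\sc Lanczos} (see {\sc Lovelock} \cite{Lo}).

Let $r=\Ric-(n-1)\kappa g$ and $z=s-n(n-1)\kappa$ be the contractions of
$Z=Z_g$. We define
\begin{equation}\label{L}
 \cL(g):=\int\Big(Q(Z)+4(n-3)\kappa z+8(n-1)(n-3)\kappa^2\Big).
\end{equation}

\begin{lemma}\label{var}
The derivative of $\cL$ at $g$ in the direction $h$ is
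$-\int\langle H(Z_g),h\rangle$. In particular its modulus is at most
$C\int|Z_g|^2|h|$.
\end{lemma}

\begin{proof}
Put $P=(n-1)(n-2)(n-3)(n-4)$. Substituting the definition of $Z$ gives
\begin{align*}
 Q(\Rm)&=Q(Z)+2(n-2)(n-3)\kappa z+n(n-1)(n-2)(n-3)\kappa^2,\\
 G(\Rm)&=G(Z)-\tfrac12(n-1)(n-2)\kappa g,\\
 H(\Rm)&=H(Z)+2(n-3)(n-4)\kappa\,G(Z)-\tfrac12P\kappa^2g .
\end{align*}
By the first identity
\[
 \cL(g)=\int\Big(Q(\Rm)-2(n-3)(n-4)\kappa s+P\kappa^2\Big).
\]
Hence the negative gradient of $\cL$ is
\[
 H(\Rm)-2(n-3)(n-4)\kappa\,G(\Rm)-\tfrac12P\kappa^2g,
\]
which equals $H(Z)$ by the other two identities.
\end{proof}

\begin{lemma}\label{split}
There are $b_0,b_1$, depending only on $n$, such that for all $g$
\[
 360a_2(g)+b_1\kappa a_1(g)+b_0\kappa^2a_0(g)
 =\frac32E(g)+\frac92\int z^2+\frac12\cL(g).
\]
\end{lemma}

\begin{proof}
The function $5s^2-2|\Ric|^2+2|\Rm|^2$ differs from
\[
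 5z^2-2|r|^2+2|Z|^2=\tfrac32|Z|^2+\tfrac92z^2+\tfrac12Q(Z)
\]
by a linear combination of $\kappa s$ and $\kappa^2$. The integrand in
\eqref{L} differs from $Q(Z)$ by such a combination as well. Now use
\eqref{a012}.
\end{proof}

So we have to show that $|\cL(g)-\cL(g_0)|$ is small compared with
$E(g)$. We first do this in a $C^\infty$--neighborhood of $g_0$. The
argument is the usual one for quadratic curvature functionals
(cf.\ \cite{GV}).

\begin{proposition}\label{loc}
For $\theta>0$ there is a $C^\infty$--neighborhood $\mathcal U_\theta$
of $g_0$ on which $|\cL(g)-\cL(g_0)|\le\theta E(g)$.
\end{proposition}

\begin{proof}
In this proof the operators and norms are those of $g_0$, and constants
may depend on $(M,g_0)$. Let $Z'$ be the linearization of
$g\mapsto Z_g$ at $g_0$. Let $\mathcal P$ be the space of parallel
symmetric tensors if $\kappa=0$, and $\mathcal P=0$ otherwise. We claim
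that
\begin{equation}\label{ell}
 \|h\|_{H^2}\le C\|Z'h\|_{L^2}\qquad
 \text{if }\ \dv h=0,\quad h\perp\mathcal P .
\end{equation}

The symbol of $Z'$ at $\xi\ne0$ annihilates $h$ only if $h$ vanishes on
$\xi^\perp\times\xi^\perp$. Thus $h\mapsto(Z'h,\nabla\dv h)$ has
injective symbol. By the elliptic estimate and Rellich's theorem it
suffices to show that $Z'h=0$ and $\dv h=0$ imply $h\in\mathcal P$.

For such $h$ the linearizations of $z$ and $r$ vanish (see
\cite[1.174]{Be} for the formulas). The first of these equations is
\[
 -\Delta\tr h=(n-1)\kappa\tr h .
\]
For $\kappa=1$ the positive eigenvalues of $-\Delta$ are at least $n$.
Hence $\tr h=0$ if $\kappa\ne0$, and $\tr h$ is constant if $\kappa=0$.
The second equation now reads
\[
 \nabla^*\nabla h+2\kappa h=0,
\]
which settles the cases $\kappa\ge0$. For $\kappa=-1$ we integrate by
parts and commute derivatives to find
\[
 2\int|h|^2=\int|\nabla h|^2\ge\int\nabla_ih_{jk}\nabla^jh^{ik}
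 =n\int|h|^2 .
\]
As $n\ge3$, we get $h=0$. This proves \eqref{ell}.

By the slice theorem (\cite{Eb}, cf.\ \cite[Sec.~2]{GV}) every metric
sufficiently near $g_0$ is isometric to one of the form $g=g_0+p+h$,
where
\[
 p\in\mathcal P,\qquad h\perp\mathcal P,\qquad \dv h=0,
\]
and where $\eta:=\|p\|_\infty+\|h\|_{C^4}$ is as small as we wish. Put
$g^u=g_0+p+uh$ for $0\le u\le1$. Then $Z_{g^0}=0$ and
$\cL(g^0)=\cL(g_0)$. Since $Z_{g^u}$ is a smooth function of the
$2$--jet of $p+uh$,
\[
 |Z_{g^u}-uZ'h|\le C\eta\,\big(|h|+|\nabla h|+|\nabla^2h|\big).
\]
For small $\eta$ this and \eqref{ell} give
$E(g^u)\le C\|h\|_{H^2}^2\le CE(g)$. Integrating Lemma \ref{var} over
$u$ we obtain $|\cL(g)-\cL(g_0)|\le C\eta E(g)$.
\end{proof}

\section{Audibility of constant curvature}

The following estimate is the main step. Its constants do not depend on
$T$ or on the manifold.

\begin{proposition}\label{flow}
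There are $\eps_0,C_*>0$, depending only on $n$, with the following
property. Let $g$ be $(\eps,T)$--regular with $T\le\eps\le\eps_0$, and
put $\hat g=g(T)/(1-2(n-1)\kappa T)$. Then
\[
 E(\hat g)\le C_*E(g),\qquad |\cL(\hat g)-\cL(g)|\le C_*\eps\,E(g).
\]
\end{proposition}

\begin{proof}
We may assume that $\lambda(t)=1-2(n-1)\kappa t$ lies in
$[\frac12,2]$. In the time $u=\int_0^t\lambda^{-1}$ the metrics
$g(t)/\lambda(t)$ solve
\begin{equation}\label{nrf}
 \partial_ug=-2r,\qquad 0\le u\le U,
\end{equation}
where $U\le2T\le1$. They join $g$ to $\hat g$. Along \eqref{nrf} the
function $f=|Z|$ satisfies
\begin{equation}\label{uf}
 uf\le C\eps .
\end{equation}

By the evolution equation for the curvature \cite{Ha1},
$\partial_uZ-\Delta Z$ is a universal polynomial of degree at most two
in $Z$. Its constant term vanishes, because metrics of constant
curvature $\kappa$ are stationary under \eqref{nrf}. Furthermore
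$|\partial_ug|\le Cf$. Therefore we have for $p=2,3$
\begin{equation}\label{fp}
 \Big|\frac d{du}\int f^p-p\int f^{p-2}\langle Z,\Delta Z\rangle\Big|
 \le C\int(f^{p+1}+f^p).
\end{equation}
Put
\[
 e=\sup_{0\le u\le U}\int f^2,\qquad
 A=\int_0^U\!\!\int|\nabla Z|^2\,du,\qquad
 I=\int_0^U\!\!\int f^3\,du .
\]
These numbers are finite, since the flow is smooth up to $u=0$. From
\eqref{fp} with $p=2$ and Gronwall's lemma we get
\begin{equation}\label{eA}
 e+A\le C\big(E(g)+I\big).
\end{equation}

To estimate $I$ we integrate by parts in $u$:
\[
 I=U\int f^3\Big|_{u=U}-\int_0^Uu\,\Big(\frac d{du}\int f^3\Big)du .
\]
Since $|\nabla(fZ)|\le2f|\nabla Z|$, inequality \eqref{fp} with $p=3$
gives
\[
 \Big|\frac d{du}\int f^3\Big|\le C\int f\,\big(|\nabla Z|^2+f^3+f^2\big).
\]
Every term in the formula for $I$ now contains a factor $uf$. Hence
\eqref{uf} and \eqref{eA} imply
\[
 I\le C\eps\,(e+A+I)\le C\eps\big(E(g)+I\big).
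\]
For small $\eps_0$ we conclude that $I\le C\eps E(g)$, and then
$e\le CE(g)$ by \eqref{eA}. Finally, Lemma \ref{var} with $h=-2r$ gives
$|\cL(\hat g)-\cL(g)|\le CI$.
\end{proof}

The next lemma reduces case (ii) of Theorem \ref{A} to case (i). It
rests on the standard smoothing of a Gromov--Hausdorff approximation.

\begin{lemma}\label{gh}
Let $K\ge0$ and $\eps,\beta>0$. There are $\delta>0$ and
$0<T\le\min(\eps,\beta)$ such that every $(N,g)$ satisfying condition
{\rm(ii)} of Theorem \ref{A} is $(\eps,T)$--regular, and $(N,g(T))$ is
isometric to $(M,g')$ for a metric $g'$ with
$(1-\beta)g_0\le g'\le(1+\beta)g_0$.
\end{lemma}

\begin{proof}
We are free to decrease $\eps$. By $o(1)$ we denote quantities which
tend to zero with $\eps$, uniformly in $(N,g)$.

Choose $\rho$ small, and then $\delta$ small. By volume convergence
$(N,g)$ then satisfies the hypothesis of Theorem \ref{F2} for the given
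$\eps$. Put
\[
 T=\min(\tau\rho^2,\eps,\beta),\qquad \ell=\tfrac14c(n)\sqrt T .
\]
Decreasing $\delta$ further, we have $\Vol g\le(1+\eps)\Vol g_0$, and
there is a Borel map $\pi:N\to M$ with
\[
 |d_{g_0}(\pi x,\pi y)-d_g(x,y)|\le\eps\ell\qquad\text{for all }x,y.
\]
From now on $N$ carries the metric $g(T)$, and $M$ is isometrically
embedded in some $\mathbb R^L$.

By Theorem \ref{F2}, $\pi$ changes distances within $B(x,\ell)$ by at
most $C\eps\ell$. Normal coordinates on $B(x,\ell)$ and on
$B(\pi x,2\ell)$ are bi--Lipschitz with constant $1+o(1)$. A map of the
Euclidean unit ball into $\mathbb R^n$ which fixes $0$ and changes
distances by $o(1)$ is uniformly within $o(1)$ of an orthogonal map. So
there is a linear isometry $A_x:T_xN\to T_{\pi x}M$ with
\begin{equation}\label{aff}
 \pi(\exp_xv)=\pi x+A_xv+o(1)\,\ell,\qquad|v|\le\ell .
\end{equation}

Fix a smooth function $\chi\ge0$ with support in $[0,1)$ which equals
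$1$ near $0$, and define the smooth map
\[
 F(x)=\frac{\int_N\chi(d(x,y)/\ell)\,\pi(y)\,dy}
 {\int_N\chi(d(x,y)/\ell)\,dy}\in\mathbb R^L .
\]
For $y=\exp_xv$ the gradient of $d(\cdot,y)$ at $x$ is $-v/|v|$, and
$dy=(1+o(1))\,dv$. Inserting \eqref{aff} into the formulas for $F$ and
$dF$ we obtain
\[
 F(x)=\pi x+o(1)\,\ell,\qquad dF_x=A_x+o(1).
\]
Compose $F$ with the nearest point projection onto $M$. The result is a
smooth map $N\to M$ whose differential is everywhere within $o(1)$ of
an isometry. In particular it is a covering.

The lower bound $s\ge-nK$ is preserved by the Ricci flow. Hence
\[
 \Vol g(T)\le e^{nKT}\Vol g\le(1+o(1))\Vol g_0 .
\]
For small $\eps$ the covering therefore has one sheet, and it is the
required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We show that for every $\theta>0$ there is $\delta>0$ such that each of
(i) and (ii) implies
\begin{equation}\label{goal}
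 |\cL(g)-\cL(g_0)|\le\theta E(g).
\end{equation}
Then \eqref{main} follows from Lemma \ref{split} and \eqref{goal} with
$\theta=1$.

Put $\theta'=\theta/(2C_*)$ and $\eps=\min(\theta',\eps_0)$. Suppose
that $g$ is $(\eps,T)$--regular with $T\le\eps$, and that the metric
$\hat g$ of Proposition \ref{flow} satisfies \eqref{goal} with $\theta'$
in place of $\theta$. Then
\[
 |\cL(g)-\cL(g_0)|\le C_*\eps E(g)+\theta'E(\hat g)\le\theta E(g).
\]
It remains to verify these two assumptions.

In case (i) fix a small $T\le\eps$. By Theorem \ref{F1} the metric $g$
is $(\eps,T)$--regular for small $\delta$. We have
$g_0(T)=(1-2(n-1)\kappa T)g_0$. So the same theorem shows that
$\varphi_T^*\hat g\to g_0$ in $C^\infty$ as $\delta\to0$, uniformly in
$g$. For small $\delta$ this metric lies in $\mathcal U_{\theta'}$, and
Proposition \ref{loc} applies. This proves \eqref{goal} in case (i) for
every $\theta$.

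In case (ii) we use Lemma \ref{gh}. If $\beta$ is small enough, then
$\hat g$ is isometric to a metric to which case (i) applies with
$\theta'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{S}]
The manifold has the volume of $S^n$. After rescaling by a factor close
to $1$ it has $\Ric\ge n-1$ and almost maximal volume. By Colding's
theorem it satisfies condition (ii) of Theorem \ref{A}, with $M=S^n$ and
$K=0$, if $\delta(n)$ is small. So it has constant curvature $1$. A
spherical space form with the volume of $S^n$ is $S^n$.
\end{proof}

\begin{remark}
The proof shows that $N$ is diffeomorphic to $M$ in case (ii) as well.
Thus for $\kappa=-1$ Mostow's rigidity theorem turns the last assertion
of Theorem \ref{A} into the statement that $(N,g)$ is isometric to
$(M,g_0)$.
\end{remark}

\section{Compactness of isospectral families}

For $k\ge3$ we compare the two integrals
\[
 N_k(g):=\int|\Rm|^k,\qquad D_k(g):=\int|\nabla^{k-2}\Rm|^2,
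\]
which scale in the same way as $a_k$.

\begin{lemma}\label{int}
Let $l\ge3$, $0\le j_i\le k-2$ and $\sum_{i=1}^l(j_i+2)=2k$. For
$\eta>0$ there is $C_\eta=C(n,k,\eta)$ with
\[
 \int\prod_{i=1}^l|\nabla^{j_i}\Rm|\le\eta D_k+C_\eta N_k .
\]
A bound of the same form holds for the modulus of any given higher term
of weight $2k$.
\end{lemma}

\begin{proof}
Put $p_j=2k/(j+2)$ and $x_j=\|\nabla^j\Rm\|_{L^{p_j}}$ for
$0\le j\le k-2$. Then $p_j\ge2$ and $2/p_j=1/p_{j-1}+1/p_{j+1}$.
{\sc Hamilton}'s interpolation inequality \cite[Sec.~12]{Ha1}, whose
constant is independent of the metric, gives
$x_j^2\le Cx_{j-1}x_{j+1}$. Hence
\begin{equation}\label{xj}
 x_j\le C\,x_0^{1-j/(k-2)}\,x_{k-2}^{j/(k-2)} .
\end{equation}
Since $\sum1/p_{j_i}=1$, H\"older's inequality bounds the integral by
\[
 C\,D_k^{(k-l)/(k-2)}\,N_k^{(l-2)/(k-2)} .
\]
The exponents add up to $1$ and the second is positive. So the first
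assertion follows from Young's inequality.

In a higher term $\sum j_i\le2k-6$. If one $j_i$ exceeds $k-2$, we
integrate by parts until it equals $k-2$. The other factors then carry
at most $k-4$ derivatives in total, and the first assertion applies.
\end{proof}

\begin{lemma}\label{Dk}
For $k\ge3$ one has $D_k\le C\,(|a_k|+N_k)$.
\end{lemma}

\begin{proof}
Put $m=k-2\ge1$. By the second Bianchi identity,
$\Delta\Rm$ is a linear combination of components of $\nabla^2\Ric$,
plus $\Rm*\Rm$. Commuting derivatives and integrating by parts we get,
up to higher terms of weight $2k$,
\[
 D_k=-\int\langle\nabla^{m-1}\Rm,\Delta\nabla^{m-1}\Rm\rangle
 =\int\nabla^m\Rm*\nabla^m\Ric .
\]
The last integral is at most $\frac12D_k+C\int|\nabla^m\Ric|^2$. Now
\eqref{lead} and Lemma \ref{int} with small $\eta$ give the claim.
\end{proof}

In general nothing allows us to absorb $N_k$ into $D_k$. For
$(\eps,T)$--regular metrics the argument of Proposition \ref{flow} does
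this.

\begin{proposition}\label{GN}
For $k\ge3$ and $0<\eta\le1$ there is $\eps=\eps(n,k,\eta)>0$ such that
every $(\eps,T)$--regular metric satisfies
\[
 N_k(g)\le\eta D_k(g)+2N_k(g(T)).
\]
\end{proposition}

\begin{proof}
We regard $N_k$ and $D_k$ as functions of $t$ along the Ricci flow. Put
$f=|\Rm|$ and
\[
 \mathcal D=\int_0^TD_{k+1}\,dt,\qquad
 \mathcal N=\int_0^TN_{k+1}\,dt,\qquad
 \mathcal J=\int_0^T\!\!\int\big(f^{k-2}|\nabla\Rm|^2+f^{k+1}\big)\,dt .
\]
The product $f^{k-2}|\nabla\Rm|^2$ has $k\ge3$ factors and weight
$2(k+1)$. So Lemma \ref{int} gives for every $\sigma>0$
\begin{equation}\label{J}
 \mathcal J\le\sigma\mathcal D+C_\sigma\mathcal N .
\end{equation}

Recall from \cite[Sec.~13]{Ha1} that
\[
 (\partial_t-\Delta)\nabla^m\Rm=\sum_{a+b=m}\nabla^a\Rm*\nabla^b\Rm .
\]
For $m=k-2$ this shows that $D_k'+2D_{k+1}$ is a higher term of weight
$2(k+1)$. Hence $D_k'\le-D_{k+1}+CN_{k+1}$ by Lemma \ref{int}, and
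\begin{equation}\label{DD}
 \mathcal D\le D_k(0)+C\mathcal N .
\end{equation}
For $m=0$ an integration by parts gives
\begin{equation}\label{Np}
 |N_p'|\le C\int\big(f^{p-2}|\nabla\Rm|^2+f^{p+1}\big),\qquad p=k,\ k+1 .
\end{equation}

We use \eqref{Np} with $p=k+1$, the bound $tf\le\eps$, and \eqref{J}
with $\sigma=1$:
\[
 \mathcal N=TN_{k+1}(T)-\int_0^TtN_{k+1}'\,dt
 \le\eps N_k(T)+C\eps\,(\mathcal D+\mathcal N).
\]
Put $S=D_k(0)+N_k(T)$. Together with \eqref{DD} this yields, for small
$\eps$,
\[
 \mathcal N\le C\eps S,\qquad\mathcal D\le CS .
\]
Finally \eqref{Np} with $p=k$ and \eqref{J} give
\[
 N_k(0)\le N_k(T)+C\mathcal J\le N_k(T)+C(\sigma+C_\sigma\eps)\,S .
\]
Choose first $\sigma$ and then $\eps$ so small that
$C(\sigma+C_\sigma\eps)\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $k=2n$. Choose $\eta\le1$ such that $C\eta\le\frac12$ for the
constant $C$ of Lemma \ref{Dk}, and let $\eps=\eps(n)$ be given by
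Proposition \ref{GN}. If $\delta$ is small, then by Theorem \ref{F1},
respectively Theorem \ref{F2}, all members of $\mathcal F$ are
$(\eps,T)$--regular with a common $T>0$.

The volume of $g(T)$ is bounded on $\mathcal F$. In case (i) this
follows from Theorem \ref{F1}. In case (ii) it follows from the bound on
$a_0$ and the lower bound on the scalar curvature. Hence
$N_k(g(T))\le(\eps/T)^k\Vol g(T)$ is bounded. Lemma \ref{Dk} and
Proposition \ref{GN} give
\[
 D_k(g)\le2C\big(|a_k(g)|+2N_k(g(T))\big).
\]
Thus $D_k$ and $N_k$ are bounded on $\mathcal F$. By \eqref{xj} and the
volume bound, $|\Rm|$ is bounded in $W^{1,p}$ for $p=2k/3>n$.

For each $p>n$ the embedding $W^{1,p}\subset L^\infty$ holds with a
constant that is uniform on $\mathcal F$. This is obvious in case (i).
In case (ii) it follows from the lower bounds on the Ricci curvature and
on the volume of balls \cite[Chap.~3]{He}. Hence $\sup|\Rm|$ is bounded
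on $\mathcal F$.

Now let $k\ge3$ be arbitrary. Then $N_k$ is bounded, and so is $D_k$ by
Lemma \ref{Dk}. By \eqref{xj} each $\nabla^j\Rm$ is bounded in $L^p$ for
all finite $p$, and therefore in $L^\infty$.

The volumes of balls of a fixed radius are bounded below, and the total
volume is bounded above. So the diameter is bounded above, and by
\cite{CGT} the injectivity radius is bounded below. The
Cheeger--Gromov compactness theorem (see \cite{Ha2}) finishes the
proof.
\end{proof}

\begin{corollary}
Let $n\ge3$.
\begin{enumerate}
\item[\rm1.] An isospectral family of closed $n$--manifolds with
$\Ric\ge-K$ and $\inj\ge i_0>0$ is precompact in the
$C^\infty$--topology.
\item[\rm2.] Suppose that a sequence of mutually isospectral closed
$n$--manifolds converges to a closed Riemannian $n$--manifold, either
uniformly as a sequence of metrics, or in the Gromov--Hausdorff sense
with $\Ric\ge-K$. Then it converges in $C^\infty$ modulo
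diffeomorphisms.
\end{enumerate}
\end{corollary}

\begin{proof}
In 1.\ the $C^\alpha$--harmonic radius is bounded below by
{\sc Anderson} and {\sc Cheeger} \cite{AC}. Thus \eqref{ae} holds with a
common $\rho$.

In 2.\ a tail of the sequence satisfies condition (i) of Theorem
\ref{B} or, by volume convergence, condition (ii). Every smooth
subsequential limit is isometric to the given limit.
\end{proof}

\begin{remark}
The smallness of $\eps$ is used in an essential way in Propositions
\ref{flow} and \ref{GN}. We do not know how to derive any such
small--scale control from the spectrum alone. This is the point at which
the method falls short of the unrestricted problem.
\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}
\small

\bibitem{An} {\sc M. T. Anderson}: Remarks on the compactness of
isospectral sets in low dimensions. Duke Math. J. {\bf63} (1991).

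\bibitem{AC} {\sc M. T. Anderson, J. Cheeger}: $C^\alpha$-compactness
for manifolds with Ricci curvature and injectivity radius bounded below.
J. Differential Geom. {\bf35} (1992).

\bibitem{Ba} {\sc R. H. Bamler}: A Ricci flow proof of a result by
Gromov on lower bounds for scalar curvature. Math. Res. Lett. {\bf23}
(2016).

\bibitem{BGM} {\sc M. Berger, P. Gauduchon, E. Mazet}: Le spectre d'une
vari\'et\'e riemannienne. Lecture Notes in Math. 194, Springer, 1971.

\bibitem{Be} {\sc A. L. Besse}: Einstein manifolds. Springer, 1987.

\bibitem{BGO} {\sc T. P. Branson, P. B. Gilkey, B. \O rsted}: Leading
terms in the heat invariants. Proc. Amer. Math. Soc. {\bf109} (1990).

\bibitem{BPP} {\sc R. Brooks, P. Perry, P. Petersen}: Compactness and
finiteness theorems for isospectral manifolds. J. Reine Angew. Math.
{\bf426} (1992).

\bibitem{BG} {\sc P. Burkhardt-Guim}: Pointwise lower scalar curvature
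bounds for $C^0$ metrics via regularizing Ricci flow. Geom. Funct. Anal.
{\bf29} (2019).

\bibitem{CM} {\sc F. Cavalletti, A. Mondino}: Almost Euclidean
isoperimetric inequalities in spaces satisfying local Ricci curvature
lower bounds. Int. Math. Res. Not. (2020).

\bibitem{CGT} {\sc J. Cheeger, M. Gromov, M. Taylor}: Finite propagation
speed, kernel estimates for functions of the Laplace operator, and the
geometry of complete Riemannian manifolds. J. Differential Geom.
{\bf17} (1982).

\bibitem{Co1} {\sc T. H. Colding}: Shape of manifolds with positive
Ricci curvature. Invent. Math. {\bf124} (1996).

\bibitem{Co2} {\sc T. H. Colding}: Ricci curvature and volume
convergence. Ann. of Math. {\bf145} (1997).

\bibitem{Eb} {\sc D. G. Ebin}: The manifold of Riemannian metrics.
Proc. Sympos. Pure Math. XV, Amer. Math. Soc., 1970.

\bibitem{GV} {\sc M. J. Gursky, J. A. Viaclovsky}: Rigidity and
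stability of Einstein metrics for quadratic curvature functionals.
J. Reine Angew. Math. {\bf700} (2015).

\bibitem{Ha1} {\sc R. S. Hamilton}: Three-manifolds with positive Ricci
curvature. J. Differential Geom. {\bf17} (1982).

\bibitem{Ha2} {\sc R. S. Hamilton}: A compactness property for solutions
of the Ricci flow. Amer. J. Math. {\bf117} (1995).

\bibitem{He} {\sc E. Hebey}: Nonlinear analysis on manifolds: Sobolev
spaces and inequalities. Courant Lecture Notes 5, 1999.

\bibitem{HKRX} {\sc H. Huang, L. Kong, X. Rong, S. Xu}: Collapsed
manifolds with Ricci bounded covering geometry. Trans. Amer. Math. Soc.
{\bf373} (2020).

\bibitem{KL} {\sc H. Koch, T. Lamm}: Geometric flows with rough initial
data. Asian J. Math. {\bf16} (2012).

\bibitem{Ku} {\sc R. Kuwabara}: On the characterization of flat metrics
by the spectrum. Comment. Math. Helv. {\bf55} (1980).

\bibitem{Lo} {\sc D. Lovelock}: The Einstein tensor and its
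generalizations. J. Math. Phys. {\bf12} (1971).

\bibitem{OPS} {\sc B. Osgood, R. Phillips, P. Sarnak}: Compact
isospectral sets of surfaces. J. Funct. Anal. {\bf80} (1988).

\bibitem{Pe} {\sc G. Perelman}: The entropy formula for the Ricci flow
and its geometric applications. arXiv:math/0211159.

\bibitem{Sh} {\sc V. A. Sharafutdinov}: Local audibility of a hyperbolic
metric. Siberian Math. J. {\bf50} (2009).

\bibitem{Si} {\sc M. Simon}: Deformation of $C^0$ Riemannian metrics in
the direction of their Ricci curvature. Comm. Anal. Geom. {\bf10}
(2002).

\bibitem{Ta1} {\sc S. Tanno}: Eigenvalues of the Laplacian of Riemannian
manifolds. T\^ohoku Math. J. {\bf25} (1973).

\bibitem{Ta2} {\sc S. Tanno}: A characterization of the canonical
spheres by the spectrum. Math. Z. {\bf175} (1980).

\bibitem{Zh} {\sc G. Zhou}: Compactness of isospectral compact manifolds
with bounded curvatures. Pacific J. Math. {\bf181} (1997).

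\end{thebibliography}
\end{document}
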